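\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\title{Pseudoplanes definable in valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\ann}{Ann}
\DeclareMathOperator{\val}{val}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fr}{\mathfrak{r}}
\def\Ind#1#2{#1\setbox0=\hbox{$#1x$}\kern\wd0\hbox to 0pt{\hss$#1\mid$\hss}
\lower.9\ht0\hbox to 0pt{\hss$#1\smile$\hss}\kern\wd0}
\def\ind{\mathop{\mathpalette\Ind{}}\nolimits}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

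\begin{document}
\begin{abstract}
We prove that every pseudoplane definable in an algebraically closed valued field, in a henselian valued field of characteristic $0$, or in an o-minimal field interprets a finite extension of that field. No stability, minimality or topological assumption is made on the pseudoplane. In particular, we obtain that every reduct of such a field is weakly one-based or interprets the field.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{pseudoplane} is an incidence relation between points and lines in which every element is incident with infinitely many others, while only finitely many elements are incident with two given distinct ones. Zilber conjectured \cite{Zi} that an uncountably categorical pseudoplane interprets a field. Hrushovski \cite{Hr} found counterexamples, and the question became whether the conjecture holds for structures which come from geometry.

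For valued fields, this question was first studied by Kowalski and Randriambololona \cite{KR}. Extending a theorem of Marker and Pillay \cite{MP}, they recovered the field in every non-locally modular strongly minimal reduct of an algebraically closed valued field of characteristic $0$ which contains the addition. They also asked about analytic expansions, $p$-adically closed fields and the Denef--Pas language. After the work in \cite{HS,Ca1,HOP}, Castle, Hasson and Ye \cite{CHY} proved Zilber's conjecture for all strongly minimal structures definable in algebraically closed valued fields. Strongly minimal structures in o-minimal and real closed valued fields are studied in \cite{EHP,Ca2,CH}.

All these results concern stable structures. A valued field is unstable, and so are most of the structures definable in it. In the o-minimal setting, an unstable structure interprets an o-minimal one \cite{HO}, to which the trichotomy of Peterzil and Starchenko \cite{PS} applies. We know of no such method for valued fields, even for reducts of $\mathbb{Q}_p$. Here we show that no hypothesis on the theory of the structure is needed.

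\begin{definition}\label{defsparse}
A pair $(a,b)$ of finite tuples is \emph{sparse} over $C$ if $a\notin\acl(Cb)$, $b\notin\acl(Ca)$, and $(a,b)$ belongs to a $C$-definable relation which, for some $k$, contains no product of two $k$-element sets. A structure is \emph{non-linear} if some elementary extension of it contains a sparse pair over some set. Imaginary elements are not allowed here.
\end{definition}

A structure is \emph{definable} in a field $\bK$ if its universe and its basic relations are $\bK$-definable subsets of Cartesian powers of $K$. All valuations are non-trivial.

\begin{theorem}\label{main}
Suppose that $\bK$ is one of the following:
\begin{itemize}
\item an algebraically closed valued field, of any characteristic;
\item a $1$-h-minimal valued field of characteristic $0$;
\item an o-minimal expansion of a real closed field.
\end{itemize}
Then every non-linear structure definable in $\bK$ interprets a field which is $\bK$-definably isomorphic to a finite extension of $K$.
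\end{theorem}

\begin{cor}\label{corpp}
Every pseudoplane definable in $\bK$, in the language of incidence alone, interprets a finite extension of $K$.
\end{cor}

Recall that a structure is \emph{geometric} if $\acl$ satisfies exchange in the models of its theory and $\exists^\infty$ is eliminated. For such structures, the role of local modularity is played by the \emph{weak one-basedness} of Berenstein and Vassiliev \cite{BV}.

\begin{cor}\label{corred}
A geometric structure definable in $\bK$ is weakly one-based or interprets a finite extension of $K$. Every reduct of $\bK$ is weakly one-based or interprets the field $K$.
\end{cor}

\begin{remark}
\begin{enumerate}
\item The $1$-h-minimal fields include all henselian valued fields of characteristic $0$, also with angular components or with the usual analytic structures \cite{CHR,CHRV}. Thus Corollary \ref{corred} gives the field case of the Peterzil--Starchenko theorem for arbitrary reducts of $\mathbb{Q}_p$, $\mathbb{C}_p$ and $\mathbb{C}((t))$. The reduct need not contain the addition or any trace of the topology.
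\item A strongly minimal structure which is not locally modular is non-linear, so Theorem \ref{main} contains the theorem of \cite{CHY} quoted above. We do not use that theorem.
\item Corollary \ref{corpp} fails if ``definable'' is replaced by ``interpretable'' (Remark \ref{remend}).
\end{enumerate}
\end{remark}

The proofs in the strongly minimal case recognize tangent curves by counting intersection points. They depend on the fact that the number of such points is generically constant, which fails without stability. Our substitute is Lemma \ref{almostbox}: after suitable reductions, every relation which holds of an independent tuple almost contains a box, whose sides are definable in the reduct. The same lemma replaces the group configuration theorem when there is no strongly minimal set.

Section \ref{secprel} contains the facts about $\bK$ which we use. Theorem \ref{main} is proved in Section \ref{secproof}. In Section \ref{secend} we deduce the corollaries and discuss the limits of the theorem.

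\section{Preliminaries on valued fields}\label{secprel}

We fix $\bK$ as in Theorem \ref{main}; the o-minimal case needs no separate treatment. For given formulas, the conclusion of the theorem is a first order property of their parameters. So we may assume that $\bK$ is a saturated monster model.

The symbol $K_0$ always denotes a small elementary substructure which contains the data fixed so far and is sufficiently saturated over them. We write $a\approx b$ if $a-b$ lies in every $K_0$-definable neighborhood of $0$.

\begin{theorem}[Dimension]\label{dimension}
The structure $\bK$ is geometric. For the associated dimension, non-empty open definable subsets of $K^d$ have dimension $d$, and $\dim(\overline X\setminus X)<\dim X$ for every non-empty definable $X$. An $A$-definable function on $K^d$ is continuous near every point $a$ with $\dim(a/A)=d$.
\end{theorem}

See \cite{vdD} and \cite[Section 2]{AH}; for algebraically closed valued fields this follows from quantifier elimination. An element of an $A$-type-definable set is \emph{generic} in it over $A$ if its dimension over $A$ is as large as possible.

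\begin{lemma}\label{local}
Let $A\subseteq K_0$ and let $a$ be a tuple from $K_0$.
\begin{enumerate}
\item If $a'\approx a$, then $\dim(a'/A)\geqslant\dim(a/A)$. If equality holds, then $\tp_\bK(a'/A)=\tp_\bK(a/A)$.
\item Suppose that $a$ is generic over $A$ in an $A$-type-definable set $X$, and let $a^\circ$ be a subtuple which is a basis of $a$ over $A$. Then some neighborhood of $a$ in $X$ consists of realizations of $\tp_\bK(a/A)$ and is the graph of a continuous definable map on an open neighborhood of $a^\circ$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), $a$ lies in the closure of every $A$-definable set containing $a'$, and we apply Theorem \ref{dimension}. For (2), separate $a$ from its other conjugates over $Aa^\circ$ by a ball with generic center and radius. This gives a tuple $e$ from $K_0$ such that $\dim(a/Ae)=\dim(a/A)$ and $a=g(a^\circ)$ for an $Ae$-definable map $g$, which is continuous near $a^\circ$. By (1), applied over $Ae$, the assertion holds for the points $a'\approx a$. It holds in a neighborhood by saturation.
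\end{proof}

\begin{theorem}[Preparation]\label{prep}
Let $a\in K_0$ be a single element and let $A\subseteq K$ be any small set. If the set $\{a'\mid a'\approx a\}$ is disjoint from $\acl_\bK(A)$, then all its elements have the same type over $A$.
\end{theorem}

This is immediate from the definitions of o-minimality and of $1$-h-minimality (see \cite[Section 2]{AH}). In an algebraically closed valued field, one uses quantifier elimination and factors polynomials over $\acl_\bK(A)$.

\begin{lemma}\label{fewcritical}
Let $A\subseteq K_0$ and let $c_1,\ldots,c_N$ be tuples from $K_0$ with $\dim(c_1\ldots c_N/A)=\sum_i\dim(c_i/A)$. Let $v$ be any tuple with $\dim(v/A)<N$. Then there is $i$ such that every realization $c'\approx c_i$ of $\tp_\bK(c_i/A)$ realizes $\tp_\bK(c_i/Av)$.
\end{lemma}
\begin{proof}
Adding parameters $e$ to $A$ as in the previous proof and replacing $c_i$ by $c_i^\circ$, we may assume that $c_i$ is generic in some $K^{d_i}$. Suppose that for every $i$ there is $c_i'\approx c_i$ which is not generic over $Av$. Then $\dim(c_1'\ldots c_N'/Av)\leqslant\sum d_i-N$, whereas $\dim(c_1'\ldots c_N'/A)=\sum d_i$ by Lemma \ref{local}. This contradicts $\dim(v/A)<N$. So, for some $i$, all $c'\approx c_i$ are generic over $Av$. By Theorem \ref{prep}, we can pass from $c_i$ to $c'$, one coordinate at a time, without changing the type over $Av$.
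\end{proof}

In characteristic $0$, we call a definable map on an open set \emph{smooth} if its iterated partial derivatives exist, commute, and satisfy Taylor's formula of each order $r$ with a locally uniform remainder $O(|h|^{r+1})$. Smooth maps are closed under composition.

\begin{theorem}[Calculus, {\cite[Chapter 7]{vdD}} and {\cite[Sections 3 and 4]{AH}}]\label{calculus}
Let $\ch(K)=0$.
\begin{enumerate}
\item An $A$-definable function on $K^d$ is smooth near every point which is generic over $A$.
\item A definable map from a closed ball to itself with a sufficiently small Lipschitz constant has a fixed point. The inverse and implicit function theorems hold for smooth maps.
\end{enumerate}
\end{theorem}

In (1), saturation provides one neighborhood for all the orders. Thus in characteristic $0$ the graphs in Lemma \ref{local}(2) are smooth manifolds. If $a$ is generic over $A$ in such a manifold and $g$ is an $A$-definable map, then
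\begin{equation}\label{sard}
\operatorname{rank} Dg(a)=\dim(g(a)/A).
\end{equation}
Indeed, a basis of $g(a)$ extends to a basis of $(a,g(a))$, and the latter is a system of smooth coordinates near $a$. The same holds for a branch of a finite-valued $A$-definable map.

If $\bK$ is an algebraically closed valued field, then the set $X$ in Lemma \ref{local}(2) coincides near $a$ with a smooth variety. In positive characteristic we use the next two results instead of Theorem \ref{calculus}. We also use that a non-empty open subset (in the valuation topology) of an irreducible variety is Zariski dense.

\begin{theorem}[Open Mapping, {\cite[14.4.4]{EGA}} and \cite{MB}]\label{open}
Over an algebraically closed valued field, a quasi-finite morphism from an irreducible variety to a smooth variety of the same dimension is open in the valuation topology.
\end{theorem}

The paper \cite{MB} deals with absolute values. For morphisms of bounded complexity the statement is first order, so it holds for all valuations.

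\begin{theorem}[Connectedness, {\cite[XIII, 2.1]{SGA}}]\label{conn}
Let $Z$ be cut out by $r$ equations in a smooth variety of dimension $d$. If $Z$ is the union of two closed subsets which contain a point $o$ and have dimension at least $d-r$ there, then their intersection has dimension at least $d-r-1$ at $o$.
\end{theorem}

\begin{theorem}[Definable Fields, \cite{HR,AH,OPP}]\label{fields}
An infinite field definable in $\bK$ is definably isomorphic to a finite extension of $K$.
\end{theorem}

\section{The proof}\label{secproof}

Let $\cM$ be a non-linear structure definable in $\bK$. We may assume that it is definable without parameters. Then $\cM$ is saturated and eliminates $\exists^\infty$. In this section the symbols $\acl$, $\tp$, $\equiv$ and the words ``definable'', ``conjugate'' and ``independent'' refer to $\cM$, unless $\bK$ is mentioned. The symbol $\dim$ and the word ``generic'' always refer to $\bK$. Tuples from $\cM$ are never imaginary.

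\subsection{A rank}\label{secrank}

We use thorn-independence \cite{On}, computed without imaginaries, in the form given by Adler \cite{Ad}. For $C\subseteq B$, we write $a\ind_CB$ if for every $\hat B\supseteq B$ there is $a'\equiv_Ba$ such that
\begin{equation}\label{mdiv}
\acl(a'D)\cap\acl(\hat B)=\acl(D)\quad\text{whenever } C\subseteq D\subseteq\acl(\hat B).
\end{equation}
By \cite[Theorem 4.3]{Ad}, if $\ind$ has local character, then it is a strict independence relation. In particular it is then symmetric, transitive and monotone, it has finite character and extension, and $a\ind_Ca$ holds only for $a\in\acl(C)$. Let $\rk(a/C)$ be the foundation rank of forking for $\ind$.

\begin{lemma}\label{rank}
The relation $\ind$ has local character, and finite tuples have finite rank. If $a\notin\acl(C)$, then there are $D\supseteq C$ and $e\in\acl(Da)$ such that $a\ind_CD$ and $\rk(e/D)=1$.
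\end{lemma}
\begin{proof}
We define an auxiliary rank $\rho$ on definable sets. Put $\rho(X)\geqslant0$ if $X\neq\emptyset$. Put $\rho(X)\geqslant j+1$ if there are a set $D$ over which $X$ is defined, a $D$-definable family $(X_e)$ of subsets of $X$ in which each point belongs to $X_e$ for only finitely many $e$, and some $e\notin\acl(D)$ with $\rho(X_e)\geqslant j$. Replacing $e$ by a conjugate, we can enlarge $D$, and we can also arrange that $e\notin\acl_\bK(D)$. Hence induction on $j$ gives $\rho(X\cup Y)=\max(\rho(X),\rho(Y))$ and $\rho(X)\leqslant\dim X$.

Let $\rho(a/C)$ be the least value of $\rho$ on $\tp(a/C)$. Every type has an extension with the same $\rho$ over any larger set, and
\begin{equation}\label{drop}
e\in\acl(Da)\setminus\acl(D)\ \Longrightarrow\ \rho(a/De)<\rho(a/D).
\end{equation}
So $\rho(a/B)=\rho(a/C)$ implies $a\ind_CB$. This gives local character for finite $a$. It follows for infinite $a$ by compactness, since \eqref{mdiv} is expressed by a partial type in $a'$.

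Suppose that $\tp(a/B)$ forks over $C$. Take $\hat B$ witnessing this, and conjugate it over $B$ so that $a\ind_B\hat B$. We obtain $C\subseteq D\subseteq\acl(\hat B)$ and $e\in\acl(Da)\cap\acl(\hat B)$ with $e\notin\acl(D)$. By \eqref{drop}, $\rho(a/\acl(\hat B))<\rho(a/C)$, while $\rk(a/\acl(\hat B))=\rk(a/B)$. By induction, $\rk\leqslant\rho$.

As for any independence relation of finite rank, we now have the Lascar equality $\rk(ab/C)=\rk(a/Cb)+\rk(b/C)$. For the last assertion, choose $B$ above with $\rk(a/B)=\rk(a/C)-1$. Then
\[\rk(a/C)-1\leqslant\rk(a/De)=\rk(a/D)-\rk(e/D),\]
so $\rk(a/D)=\rk(a/C)$ and $\rk(e/D)=1$.
\end{proof}

Independence is equality of ranks, rank $0$ means algebraic, and $\acl$ satisfies exchange on tuples of rank one. We use these facts freely.

\subsection{Reductions}\label{secred}

We first replace a sparse pair by a family of plane curves. A \emph{circuit} over $C$ is a sequence $z=(x,y,s_1,\ldots,s_m)$ of tuples of rank one such that any $m+1$ of them are independent and the remaining one is algebraic over these (all over $C$). We write $p=(x,y)$ and $s=(s_1,\ldots,s_m)$, and think of $p$ as a point on the curve $s$. A pair $(p,b)$ \emph{splits} over $C$ if there is $D\supseteq C$ such that
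\[\rk(p/D)=\rk(p/Db)=1\quad\text{and}\quad D\ind_{Cp}b.\]
If $(p,b)$ does not split over $C$, then it does not split over any $C'\supseteq C$ with $C'\ind_Cpb$. The next result plays the role of the theorem that one-basedness is preserved under analysis \cite{Wa}.

\begin{prop}\label{circuit}
Over some set $C$ there is a circuit $(p,s)$ which does not split.
\end{prop}
\begin{proof}
Choose a sparse pair $(a,b)$ over $C$ with $\rk(ab/C)$ minimal. Then
\begin{equation}\label{min}
D\supseteq C,\ \ a\notin\acl(Db),\ \ b\notin\acl(Da)\ \Longrightarrow\ ab\ind_CD.
\end{equation}
We may enlarge $C$ independently from $ab$, and we omit $C$ from the notation.

\smallskip
{\bf Step 1.} \emph{We have $\rk(a/b)=\rk(b/a)=1$ and $r:=\rk(a)=\rk(b)\geqslant2$.}\\
By Lemma \ref{rank}, we may assume that there is $e\in\acl(a)$ of rank one. By \eqref{min} for $D=Ce$, we get $a\in\acl(be)$. So $\rk(a/b)=1$, and symmetrically $\rk(b/a)=1$. The same argument shows that no non-algebraic element of $\acl(a)$ lies in $\acl(b)$. If $r=1$, then $a\ind b$. Then $a$ is not algebraic over $k$ independent conjugates of $b$ over $a$, which contradicts sparseness.

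\smallskip
{\bf Step 2.} \emph{We may assume that $\acl(a)$ contains independent tuples $x,y$ of rank one.}\\
Choose $w_0=a,w_1=b,w_2,\ldots,w_r$ so that $(w_j,w_{j+1})$ is alternately conjugate to $(a,b)$ and to $(b,a)$, and $w_{j+1}\ind_{w_j}w_0\ldots w_j$. Suppose that $\rk(w_j/a)=j<r$. Then $a$ is not independent from $w_jw_{j+1}$, and $w_{j+1}\notin\acl(aw_j)$. By \eqref{min} for the pair $(w_j,w_{j+1})$, we get $w_j\in\acl(aw_{j+1})$, so $\rk(w_{j+1}/a)=j+1$. Therefore
\[a\ind w_r,\qquad w_{r-1}\in\acl(aw_r),\qquad\rk(w_{r-1}/w_r)=1.\]
Since $r\geqslant2$, we have $a\ind_bw_{r-1}w_r$. As $e\notin\acl(b)$, it follows that $e\notin\acl(w_{r-1}w_r)$. So $e$ and $w_{r-1}$ are independent of rank one over $w_r$. Replace $b$ by a conjugate over $a$ which is independent from $w_r$ over $a$, and add $w_r$ to $C$.

\smallskip
{\bf Step 3.} \emph{For $p=(x,y)$, the pair $(p,b)$ does not split.}\\
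By Step 1, each of $x,y$ is interalgebraic with $a$ over $b$. If $D$ splits $(p,b)$, then $a\notin\acl(Db)$. Also $D\ind_pab$, so $D\ind_ab$ and $b\notin\acl(Da)$. By \eqref{min}, $\rk(p/D)=2$, a contradiction.

\smallskip
{\bf Step 4.} \emph{Construction of $s$.}\\
Let $p_i=(x_i,y_i)$, for $i\geqslant1$, be conjugates of $p$ over $b$ which are independent over $b$. The ranks $\rk(b/p_1\ldots p_l)$ stabilize, so $\rk(p_{l+1}/p_1\ldots p_l)=1$ for some $l$. We may assume that $p=p_{l+1}$. Add $x_1,\ldots,x_l$, which are independent from $pb$, to $C$. Let $s$ be a minimal subtuple of $(y_1,\ldots,y_l)$ with $\rk(p/s)=1$. Since $s\in\acl(b)$, neither $x$ nor $y$ is algebraic over $s$. By exchange, $(p,s)$ is a circuit. Note that $b\ind_sp$.

Suppose that $D$ splits $(p,s)$. Conjugating over $ps$, we may assume that $D\ind_{ps}b$. Then $D\ind_pb$ and $b\ind_spD$. So $D$ splits $(p,b)$, contradicting Step 3.
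\end{proof}

For such a circuit, let $\fr$ be its type over $C$. We have $m\geqslant2$, since otherwise $D=Cs$ splits it.

\begin{lemma}\label{curves}
Let $(p,s)$ realize $\fr$.
\begin{enumerate}
\item If $(p,s')$ realizes $\fr$ and $s\ind_{Cp}s'$, then $p\in\acl(Css')$.
\item Suppose that $(x',y',s)$ realizes $\fr$ and $x'\notin\acl(Cps)$. If $D\supseteq Cpx'$ and $s\ind_{Cp}D$, then $y'\notin\acl(D)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (1) fails, then $Cs'$ splits $(p,s)$. If (2) fails, then $y'\in\acl(Cpx')$, because $y'\in\acl(Cx's)$ and $s\ind_{Cpx'}D$. For $p'=(x',y')$, the ranks $\rk(p'/Cp)$, $\rk(p'/Cps)$, $\rk(p/Cp')$ and $\rk(p/Cp's)$ are then all equal to $1$. So $Cp'$ splits $(p,s)$.
\end{proof}

We now compare rank and dimension. Let $q_x,q_y,q_1,\ldots,q_m$ be the types over $C$ of the entries of the circuit. Let $Q$ be the set of all realizations of these types; we treat its members as single elements. We can replace any one of these types by a given non-algebraic extension over $C'\supseteq C$: realize the extension, complete it to a realization of $\fr$ independent from $C'$, and take $C'$ as the new base.

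Choose $C$ and $\fr$ so that the sum of the dimensions of the sets of realizations of the $m+2$ types is minimal. Then no non-algebraic extension of one of them has a smaller dimension. Any two entries of the circuit are interalgebraic over the others, so all these dimensions are equal to one number $n\geqslant1$. This remains true after further replacements.

A \emph{parameter set} is a small set $A$ with $C\subseteq A\subseteq\acl(C\cup Q)$.

\begin{lemma}\label{homog}
Let $u$ be a tuple from $Q$.
\begin{enumerate}
\item For any small $C\subseteq D\subseteq M$, we have $\dim(u/D)\leqslant n\rk(u/D)$. For any small $E\subseteq K$, there is $u'\equiv_Du$ with $\dim(u'/DE)=n\rk(u/D)$.
\item Let $A\subseteq B$ be parameter sets with $B\ind_Au$, and let $A\subseteq E\subseteq K$ be small. Then $B$ has a conjugate $B'$ over $Au$ such that $\dim(u_0/EB')=\dim(u_0/E)$ for all finite subtuples $u_0$ of $u$. Here $u$ may be infinite.
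\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take a basis of $u$ over $D$ and realize its type generically, one element at a time. For (2), we have $B\subseteq\acl(At)$ for some family $t$ from $Q$ which is independent over $A$. Conjugating $t$ over $B$, we may assume that it is independent over $Au$. Now realize $\tp(t/Au)$ generically over $Eu$.
\end{proof}

In particular, a tuple $u\in Q^k$ which is generic over $A$, that is $\dim(u/A)=kn$, is independent over $A$. The converse is false in general.

We call a non-algebraic type in $Q$ over a parameter set \emph{minimal} if it has only one non-algebraic extension over each larger parameter set. The next lemma is an analogue of Buechler's dichotomy \cite{Bu}.

\begin{lemma}\label{cases}
We may assume that one of the following holds.
\begin{enumerate}
\item[(I)] The type $q_x$ contains a set $S$ of dimension $n$ whose induced structure over any parameter set is strongly minimal.
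\item[(II)] There is no minimal type in $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
If (II) fails, then after a replacement one of our $m+2$ types is minimal. Consider another entry of the circuit. Over the remaining $m$ entries, it is interalgebraic with the first one. So the number of non-algebraic extensions of its type over these entries has a finite bound, and over a parameter set where this number is maximal they are all minimal. After finitely many replacements, all $m+2$ types are minimal. Then, over any parameter set, the type of an independent tuple of their realizations is determined by the types of its entries over $C$.

Consider tuples $(x,y,s,s')$ in which each of $s_1,\ldots,s_m,s_2',\ldots,s_m'$ is non-algebraic over $Cx$ and its predecessors. This condition is type-definable. By Lemma \ref{curves}(1) and compactness, there are $\psi\in\fr$ and a formula $\chi(x,s,s')$ over $C$, always having at most $l$ solutions in $x$, such that these tuples satisfy
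\[\psi(x,y,s)\wedge\psi(x,y,s')\rightarrow\chi(x,s,s').\]
We may assume that $\psi$ is algebraic in each variable and confines $y$ to a set of dimension $n$. By compactness again, there is $X\in q_x$ such that $\exists y\,\psi(x,y,s)$ holds whenever $x\in X$ and the $s_i\models q_i$ are independent over $Cx$.

Let $D$ be a parameter set and $x\in X\setminus\acl(D)$. Take such an $s$ generic over $Dx$, and $y$ with $\psi(x,y,s)$. Then $\dim(s/Dxy)\geqslant(m-1)n$, so $s_2,\ldots,s_m$ is a basis of $s$ over $Dxy$. Let $s'\equiv_{Dxy}s$ be independent from $s$ over $Dxy$. Then $\chi(x,s,s')$ holds, and
\[\rk(ss'/D)=\rk(xss'/D)\geqslant1+m+(m-1).\]
Hence $(s,s')$ is independent over $D$, and its type over $D$ does not depend on $x$. It follows that $X$ contains at most $l$ non-algebraic types over $D$.

Choose $D$ for which their number is maximal, and a $D$-definable $S\subseteq X$ of dimension $n$ which isolates the extension of $q_x$ among them. Every subset of $S$ definable over a parameter set is finite or cofinite. Since $S\subseteq Q\cup\acl(D)$, this allows parameters from $S$. A last replacement, with base $D$, gives (I).
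\end{proof}

The two cases are treated together until Section \ref{secconf}.

\subsection{Boxes}\label{secbox}

\begin{lemma}\label{almostbox}
Let $(u,c)\in Q\times Q^k$ be independent over a parameter set $A$, and let $\varphi(x,y)\in\tp(uc/A)$. Then there are a parameter set $B\supseteq A$ with $B\ind_Auc$ and $B$-definable sets $W\ni u$ and $Y\ni c$ such that $W\setminus\varphi(M,y)$ is finite for every $y\in Y$.
\end{lemma}
\begin{proof}
The statement depends only on $\tp(uc/A)$, so we may assume that $(u,c)$ is generic over $A$. Let $c^0,\ldots,c^n$ be realizations of $\tp_\bK(c/Au)$ which are jointly generic over $Au$. Put $A'=Ac^0\ldots c^n$ and $q=\tp(u/A')$, and fix $K_0$.

Consider tuples $d_1,\ldots,d_N\in Q^k$ from $K_0$, jointly generic over $A'$, and tuples $d_i'\approx d_i$ in $Q^k$, such that the set
\[W_0=\bigcap_{i=1}^N\ \varphi(M,d_i)\mathbin{\triangle}\varphi(M,d_i')\]
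contains infinitely many realizations of $q$. By Lemma \ref{fewcritical}, $N\leqslant n$. Fix such tuples with $N$ maximal; possibly $N=0$. Let $v\in W_0$ be a realization of $q$ outside $\acl_\bK(K_0d_1'\ldots d_N')$.

By Lemma \ref{fewcritical} again, there is $j$ such that all $c'\approx c^j$ in $Q^k$ have the same $\bK$-type over $Av$. By compactness and the saturation of $K_0$, this is true of all $c'\in Q^k$ in some $K_0$-definable open neighborhood of $c^j$. Choose $d\in Q^k$ from $K_0$ in this neighborhood, generic over $A'd_1\ldots d_N$. Then
\begin{equation}\label{sametype}
(v,d')\equiv_A(v,c^j)\equiv_A(u,c)\quad\text{for all }d'\approx d\text{ in }Q^k.
\end{equation}
By the maximality of $N$, for each such $d'$ there is $X\in q$ such that the set
\[X\cap W_0\cap\bigl(\varphi(M,d)\mathbin{\triangle}\varphi(M,d')\bigr)\]
is finite. Finiteness is a definable condition on $d'$, so by compactness one $X$ works for all $d'$. Put
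\[W=X\cap W_0\cap\varphi(M,d),\qquad Y=\{y\mid W\setminus\varphi(M,y)\text{ is finite}\}.\]
These sets are definable over $B=A'd\,d_1d_1'\ldots d_Nd_N'$. We have $v\in W\setminus\acl(B)$, and $Y$ contains every $d'\approx d$ in $Q^k$. Take such a $d'$ generic over $Bv$. Then the lemma holds for $(v,d')$, and so for $(u,c)$ by \eqref{sametype}.
\end{proof}

In the next statement $u$ need not be generic, so Lemma \ref{local} does not apply to it.

\begin{prop}\label{constancy}
Let $u\in Q^k$ be independent over a parameter set $A$, and suppose that each entry $u_i$ is generic over $A$. Fix $K_0$. If $u'\in Q^k$ is generic over $K_0$ and $u'\approx u$, then $u'\equiv_Au$.
\end{prop}
\begin{proof}
For $k=1$, this follows from Lemma \ref{local}. For $k>1$, write $u=(u_1,c)$ and $u'=(u_1',c')$, and let $\varphi\in\tp(u/A)$. Take $B,W,Y$ from Lemma \ref{almostbox}. By Lemma \ref{homog}(2) and saturation, we may assume that $B\subseteq K_0$ and that each $u_i$ is generic over $B$. By induction, applied over $B$, we have $u_1'\in W$ and $c'\in Y$. Since $u_1'\notin\acl(Bc')$, the formula $\varphi(u')$ holds.
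\end{proof}

\begin{lemma}\label{box}
Assume {\rm(II)}. Let $u\in Q^k$ be independent over a parameter set $A$, and let $\varphi\in\tp(u/A)$. Then there are a parameter set $B\supseteq A$ with $B\ind_Au$ and $B$-definable sets $W_i\ni u_i$ such that $\varphi$ holds on $W_1\times\cdots\times W_k$.
\end{lemma}
\begin{proof}
Write $u=(u_1,c)$. By induction on $k$, it is enough to find a product of two sets. Applying Lemma \ref{almostbox} to all formulas and repeating this $\omega$ times, we may assume that its conclusion holds with $B=A$ for every formula in $\tp(u/A)$. Then $\tp(u/A)$ is the only type of an independent pair of realizations of $\tp(u_1/A)$ and $\tp(c/A)$.

Take $W,Y$ for $\varphi$, and let $l$ bound the sizes of the sets $W\setminus\varphi(M,y)$ for $y\in Y$. By (II), $\tp(u_1/A)$ has $l+1$ distinct non-algebraic extensions over some parameter set $B$. They contain pairwise disjoint subsets of $W$. Let $c'\equiv_Ac$ be independent over $B$. One of these subsets, say $W'$, is contained in $\varphi(M,c')$. Let $u_1'\notin\acl(Bc')$ realize the corresponding extension. Then $(u_1',c')\equiv_Au$, and this tuple lies in the box $W'\times\{y\mid W'\subseteq\varphi(M,y)\}$.
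\end{proof}

\subsection{Counting intersection points}\label{seccount}

Fix a realization $z$ of $\fr$ with $\dim(z/C)=(m+1)n$. From now on, parameter sets contain $z$. By Lemma \ref{local}, near $z$ the realizations of $\fr$ form the graph of a function $y=f(x,s)$, and this equation can also be solved continuously for each of the other variables.

Fixing all arguments of $f$ but one at their values in $z$, we get local homeomorphisms which send each point to a point interalgebraic with it over $Cz$. We use them, and a chart for $y$, to identify neighborhoods in $Q$ of all the entries of $z$ with one open neighborhood $U$ of $0$ in $K^n$, which we shrink when necessary. Then $z=0$, and $f$ is the identity in each variable when the others vanish. When we refer to $\fr$, the elements of $U$ are read in the appropriate copies. We define:
\begin{itemize}
\item $x\oplus w:=f(x,w,0,\ldots,0)$, and $y\ominus w$ as the solution $x$ of $x\oplus w=y$;
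\item $c(w,x):=f(x,\sigma(w),w)$ for $w\in U^{m-1}$, where $\sigma(w)$ is given by $f(0,\sigma(w),w)=0$.
\end{itemize}
Thus $c$ is the family of the curves through the origin. A $\bK$-definable map $g$ from an open subset of $U^k$ to $U$ is \emph{admissible} over a parameter set $A$ if $g(u)\in\acl(Au)$ for all $u$ in its domain. The maps $\oplus,\ominus,c$ are admissible, and admissible maps are closed under composition and under substitution of constants (enlarging $A$).

The next proof adapts Castle's method of detecting closure points by generic intersections \cite{Ca1,CHY}. Proposition \ref{constancy} takes the place of strong minimality.

\begin{prop}\label{detect}
Let $A$ be a parameter set and let $u\in U^k$, with each $u_i$ generic over $A$. Suppose that for every $K_0$ there is $(x^*,u^*)\approx(0,u)$ such that
\[x^*\neq0,\qquad\dim(x^*u^*/K_0)\geqslant kn,\qquad\rk(x^*u^*/A)\leqslant k.\]
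Then $u$ is dependent over $A$.
\end{prop}
\begin{proof}
Suppose that $u$ is independent. Let $\Pi_i=\{t\in U^m\mid f(0,t)=u_i\}$ and $\Pi=\prod_i\Pi_i$. Choose $t=(t_1,\ldots,t_k)\in\Pi$ with $\dim(t/Au)=k(m-1)n$. Then $t\in Q^{km}$ is independent over $A$, and each $t_i$ is generic over $A$.

Now fix $K_0$, take $(x^*,u^*)$ as in the hypothesis, and put $\pi=\tp(x^*u^*/A)$. This type has rank $k$. By Lemma \ref{local}, $\dim(x^*u_i^*/A)>n$, so $\rk(x^*u_i^*/A)=2$ for every $i$. For $t'\in Q^{km}$, let
\[\Sigma(t')=\{(x,y_1,\ldots,y_k)\models\pi\ \mid\ (x,y_i,t_i')\models\fr\text{ for all }i\}.\]
Choose $t^*\approx t$ with $f(x^*,t_i^*)=u_i^*$ for all $i$ and $\dim(t^*/K_0x^*u^*)=k(m-1)n$. Then $(x^*,u^*)\in\Sigma(t^*)$.

\smallskip
{\bf Step 1.} \emph{We have $t^*\equiv_At$.}\\
Since $x^*\notin\acl(A)$, some $u_i^*$ is algebraic over $Ax^*$ and the other $u_j^*$. Let $D$ consist of $A$ and the $t_j^*$ with $j\neq i$, and put $p=(x^*,u_i^*)$. Then $\rk(p/D)\leqslant1$ and $D\ind_{Cp}t_i^*$. As $(p,t_i^*)$ does not split, $p\in\acl(At^*)$. Hence $(x^*,u^*)\in\acl(At^*)$ and $\dim(t^*/K_0)=kmn$. Now Proposition \ref{constancy} applies.

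\smallskip
{\bf Step 2.} \emph{The set $\Sigma(t)$ is finite. If $(x,y)\in\Sigma(t)$ and $p_i=(x,y_i)$, then}
\begin{equation}\label{dims}
\dim(xy/Au)=kn,\qquad\dim(t_i/Axyu)=(m-2)n.
\end{equation}
We have
\[km=\rk(t/A)\leqslant\rk(xyt/A)\leqslant\rk(xy/A)+\sum_i\rk(t_i/Cp_i)=km.\]
So $(x,y)\in\acl(At)$, and $\Sigma(t)$ is finite by compactness. We also get $t_i\ind_{Cp_i}Axy$. Since $\rk(p_i/A)=2$, it follows that $x\notin\acl(At_i)$. Therefore the points $p_i$ and $(0,u_i)$ of the curve $t_i$ are independent over $Ct_i$. By Lemma \ref{curves}(2), $u_i\notin\acl(Axy)$, so $\rk(t_i/Axyu)\leqslant m-2$. Now
\[k(m-1)n=\dim(t/Au)\leqslant\dim(xy/Au)+\sum_i\dim(t_i/Axyu)\leqslant kn+k(m-2)n,\]
which gives \eqref{dims}.

\smallskip
{\bf Step 3.} \emph{For every $(x,y)\in\Sigma(t)$, there is $(x',y')\in\Sigma(t^*)$ with $(x',y')\approx(x,y)$.}\\
By \eqref{dims}, $(x,y)$ is a generic realization of $\pi$, we have $\dim(p_i/Au_i)=2n$, and $\dim(p_it_i/A)=(m+1)n$. So Lemma \ref{local}(2) describes $\pi$ near $(x,y)$, $\fr$ near $(p_i,t_i)$, and $Q$ near all the entries.

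Suppose that $\ch(K)>0$. Near $(x,y,t)$, the relation $(x',y')\in\Sigma(t')$ is an intersection of $k+1$ subvarieties of codimension $n$ in a smooth variety of dimension $(k+1+km)n$. Take an irreducible component through $(x,y,t)$. Its dimension is at least $kmn$, and by Step 2 its projection to $t'$ is quasi-finite near this point. We conclude by Theorem \ref{open}.

Suppose that $\ch(K)=0$. Near $(p_i,t_i)$, the type $\fr$ is the graph of a smooth map $f_i$. Near $(x,y)$, the type $\pi$ is the zero set of a submersion $g$ to $K^n$. Put
\[G(x',t')=g\bigl(x',f_1(x',t_1'),\ldots,f_k(x',t_k')\bigr).\]
By \eqref{dims}, $(x,t_i)$ is generic in $Q\times\Pi_i$ over $Au_i$. By \eqref{sard}, the map $f_i(x,\cdot)$ restricted to $\Pi_i$ is a submersion at $t_i$. So $G$ restricted to $Q\times\Pi$ is a submersion at $(x,t)$. On the other hand, $t$ is generic in $\Pi$ over $Au$ and $x\in\acl(At)$. So there is a smooth map $\xi$ on $\Pi$ near $t$ with $\xi(t)=x$ and $G(\xi(t'),t')=0$. Differentiating, we see that the derivative of $G$ along $\Pi$ takes its values in the image of $\partial_xG$. Hence $\partial_xG(x,t)$ is invertible, and we conclude by the implicit function theorem.

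\smallskip
The points of $\Sigma(t)$ lie in $K_0$ and are different from $(0,u)$. So the points given by Step 3 are distinct from each other and from $(x^*,u^*)$. Thus $|\Sigma(t^*)|>|\Sigma(t)|$, contradicting Step 1.
\end{proof}

\begin{remark}\label{rankcond}
Suppose that $u=(u',u'')$, that $g_1,g_2$ are admissible over $A$, and that
\[g_1(u'^*,x^*)=g_2(u''^*,x^*)\notin\acl_\bK(K_0x^*).\]
Then $u'^*$ and $u''^*$ are dependent over $Ax^*$, so the condition $\rk(x^*u^*/A)\leqslant k$ holds.
\end{remark}

\subsection{Calculus of derivatives}\label{seccalc}

This subsection and the next one are devoted to the following statement.

\begin{prop}\label{chart}
There are a parameter set $A$, a small set $E\supseteq A$, a field extension $F$ of $K$ of degree $n$, and a homeomorphism $\theta$ from an open subset of $U$ onto a neighborhood of $0$ in $F$, with the following properties. Both $F$ and $\theta$ are $\bK$-definable over $E$. Identifying points with their images under $\theta$, we have
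\begin{equation}\label{alg}
\alpha+\beta,\ \alpha-\beta,\ \alpha\beta\in\acl(A\alpha\beta)
\end{equation}
for every pair $(\alpha,\beta)$ which is generic over $E$ and sufficiently close to $0$.
\end{prop}

The assertion about $\alpha-\beta$ follows by exchange from the one about sums. Adding and composing curves in order to add and multiply their slopes is the method of \cite{MP,PS,KR}, and a ring of Jacobian matrices is used in \cite{EHP}.

We assume in this subsection that $\ch(K)=0$. Then $\oplus,\ominus,c$ are smooth, and the derivatives of $\oplus$ and $\ominus$ at the origin are $+$ and $-$. Put $V=K^n$. A \emph{family} is a smooth admissible map $g(u,x)$, defined for $x$ near $0$, such that $g(u,0)=0$. Its \emph{slope} is the matrix $J_g(u)=\partial_xg(u,0)$.

\begin{lemma}\label{tangent}
Let $g_1,g_2$ be families over $A$, and suppose that each entry of $u'$ and of $u''$ is generic over $A$. Suppose that $J_{g_1}(u')v=J_{g_2}(u'')v$ for some $v\in V$, and that the maps $J_{g_1}(\cdot)v$ and $J_{g_2}(\cdot)v$ are submersions to $V$ at $u'$ and $u''$ respectively. Then $(u',u'')$ is dependent over $A$.
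\end{lemma}
\begin{proof}
Let $L_1,L_2$ be the derivatives of the two submersions, and let $k$ be the length of $(u',u'')$. Fix $K_0$ and a scalar $\lambda\approx0$, $\lambda\neq0$. The constants implicit in $O(\cdot)$ will lie in $K_0$. Choose $x^*=\lambda v+O(\lambda^2)$ and $u''^*=u''+O(\lambda)$, jointly generic over $K_0\lambda$, and put $y^*=g_2(u''^*,x^*)$. The derivative of $g_2(\cdot,x^*)$ at $u''^*$ is $\lambda L_2+O(\lambda^2)\neq0$. So $y^*\notin\acl_\bK(K_0x^*)$ by \eqref{sard}.

Let $\Phi(\eta)=g_1(u'+\eta,x^*)$ for $\eta=O(\lambda)$. Since $g_1(\cdot,0)=0$, the first derivative of $\Phi$ is $\lambda L_1+O(\lambda^2)$ and the second one is $O(\lambda)$. Taylor's formula gives
\[\Phi(0)=y^*+O(\lambda^2),\qquad\Phi(\eta)-\Phi(\eta')=\lambda L_1(\eta-\eta')+O(\lambda^2|\eta-\eta'|).\]
Select $n$ scalar coordinates of $\eta$ on which $L_1$ is invertible, and give the others values of size $O(\lambda)$, generic over everything chosen so far. In the selected coordinates, the map $\eta\mapsto\eta-(\lambda L_1)^{-1}(\Phi(\eta)-y^*)$ preserves a ball of radius $O(\lambda)$ and has Lipschitz constant $O(\lambda)$. Its fixed point gives $u'^*\approx u'$ with $g_1(u'^*,x^*)=y^*$ and $\dim(x^*u'^*u''^*/K_0)\geqslant kn$. We conclude by Proposition \ref{detect} and Remark \ref{rankcond}.
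\end{proof}

Let $R\subseteq\operatorname{End}(V)$ be the $K$-linear span of the derivatives at $0$ of all smooth admissible germs $(U,0)\to(U,0)$. It is a $K$-algebra with $1$.

\begin{lemma}\label{cyclic}
There is a family $h$ such that $J_h(0)=0$ and $J_h$ is a submersion to $R$ at $0$. Moreover, $Rv=V$ for some $v\in V$.
\end{lemma}
\begin{proof}
Consider the smooth admissible germs $b(w,x)$ at the origin of $U^2$ with $b(0,x)=b(w,0)=0$. Let $T_b:V\times V\to V$ be the mixed second derivative of $b$ at the origin. The matrices $\partial_xb(w,0)$ and $\partial_wb(0,x)$ lie in $R$ for all small $w$ and $x$. Differentiating, we get
\[T_b(\tau,\cdot)\in R\quad\text{and}\quad T_b(\cdot,v)\in R\qquad(\tau,v\in V).\]
Let $R_1$ be the span of all the matrices $T_b(\tau,\cdot)$. It is a left ideal of $R$, since $b$ can be composed with admissible germs.

We claim that $R_1=R$. For $w_0\in U^{m-1}$ near $0$, consider the germ $c(w_0\oplus w,x)\ominus c(w_0,x)$, where $w$ is added to one chosen entry of $w_0$. These germs show that the derivative of $J_c$ at $w_0$ takes its values in $R_1$. By \eqref{sard}, $J_c$ is constant modulo $R_1$ near a generic point. So $J_c(w)-J_c(w')\in R_1$ for some pair $(w,w')$ generic over $Cz$. Let $s,s'$ be the corresponding curves through the origin. By Lemma \ref{curves}(1), this common point is algebraic over $Css'$, and hence $\dim(ss'/C)=2mn$. By Lemma \ref{local}, there is a smooth map $\xi$ near $(s,s')$ with $\xi(s,s')=0$ and $f(\xi(t,t'),t)=f(\xi(t,t'),t')$. Differentiating in $t$, we get
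\[(J_c(w)-J_c(w'))\,\partial_t\xi=-\partial_sf(0,s).\]
The right-hand side is surjective. So $R_1$ contains an invertible matrix, which proves the claim.

We can now take $h(u,x)=b_1(u_1,x)\oplus\cdots\oplus b_k(u_k,x)$, with any bracketing, where the spaces $T_{b_i}(V,\cdot)$ span $R$.

The algebra $R$ has finitely many maximal two-sided ideals $\mathfrak m$. Choose $v$ outside all those subspaces $\mathfrak mV$ which are proper. Let $\mathfrak a$ be the annihilator of $V/Rv$. By the claim, $Rv=\sum_bT_b(V,v)$. Each $T_b(\cdot,v)$ therefore lies in $\mathfrak a$, and $Rv=\mathfrak aV$. If $Rv\neq V$, let $\mathfrak m$ be the annihilator of a simple quotient of $V/Rv$. Then $v\in\mathfrak aV\subseteq\mathfrak mV\neq V$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chart} in characteristic $0$]
Let $h(u,x)$, with $u\in U^k$, be admissible over $A$. Let $E\supseteq A$ be a small set over which the charts, $R$ and $h$ are $\bK$-definable. We enlarge $A$ and $E$ when new constants appear.

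\smallskip
{\bf Step 1.} \emph{We have $\dim R=n$.}\\
Let $v\in V$ be generic over $E$. Then $Rv=V$, since this is a Zariski open condition. Let $r$ be a small element of $\ann_R(v)$, generic in this space over $Ev$. Choose a small $u'$ generic over $Evr$, and then $u''$ generic over $Evru'$ in the fiber $J_h(u'')=J_h(u')+r$. Then $u''$ is also generic in $U^k$ over $Evr$. By Lemma \ref{tangent} and Lemma \ref{homog},
\[(2k-1)n\geqslant\dim(u'u''/E)=\dim(r/E)+2kn-\dim R.\]
So $\dim(r/E)\leqslant\dim R-n=\dim(r/Ev)$. Hence $v$ is generic over $Er$, and $rv=0$ forces $r=0$. Thus $\ann_R(v)=0$ and $\dim R=n$.

\smallskip
{\bf Step 2.} \emph{There is $\theta$ satisfying \eqref{alg} with $F=R$.}\\
Keep $u',u''$ as above. Since the pair is dependent, some entry of $u'$, say $u_1'$, is algebraic over $Au''$ and the other entries. The tuples $u'$ and $u''$ are $\bK$-independent over $E$ and their common slope. Hence $u_1'\in\acl_\bK(E,J_h(u'),u_2',\ldots,u_k')$. By \eqref{sard}, the derivative of $J_h$ in the first variable is invertible at $u'$. So the slope $\theta$ of the family
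\[b(w,x)=h(w,u_2',\ldots,u_k',x)\ominus h(u',x)\]
is a diffeomorphism from a neighborhood of $u_1'$ onto a neighborhood of $0$ in $R$. The families $b(w_1,x)\oplus b(w_2,x)$ and $b(w_1,b(w_2,x))$ have the slopes $\theta(w_1)+\theta(w_2)$ and $\theta(w_1)\theta(w_2)$. Generic elements of $R$ are invertible, so Lemma \ref{tangent} applies to each of these families together with $b(w_3,x)$. This gives \eqref{alg}.

\smallskip
{\bf Step 3.} \emph{The algebra $R$ is a field.}\\
Let $\gamma\in R$ be small, and let $L$ be one of the maps $\alpha\mapsto\gamma\alpha$ and $\alpha\mapsto\gamma\alpha-\alpha\gamma$. Take small $\alpha,\delta,\zeta$ jointly generic over $E\gamma$, and put $D=A\cup\{\delta,\gamma+\delta,\zeta\}$. In the expression
\[\gamma\alpha+\zeta=((\gamma+\delta)\alpha+\zeta)-\delta\alpha,\]
each operation is applied to a pair which is generic over $E$. We can then subtract $\alpha\gamma$ in the same way. So $L(\alpha)+\zeta\in\acl(D\alpha)$. By exchange, either $L(\alpha)+\zeta\in\acl(D)$, or $\alpha$ is algebraic over $D$ and $L(\alpha)+\zeta$. Thus $L$ is zero or injective. It follows that $\gamma$ is zero or invertible. It also follows that $\gamma$ is central, because the second map vanishes at $1$. Every element of $R$ has a small non-zero scalar multiple, so we are done.
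\end{proof}

\subsection{Positive characteristic}\label{secpos}

Now $\bK$ is an algebraically closed valued field of characteristic $\ell>0$. In \cite{Ca1,CHY}, the analogue of the next lemma is derived from purity of ramification.

\begin{lemma}\label{none}
We have $n=1$.
\end{lemma}
\begin{proof}
Put $A=Cz$ and $k=2(m-1)$, and let $w_0\in U^{m-1}$ be generic over $A$. Near the point $o=(0,0,w_0,w_0)$, the set
\[Z=\{(x,y,w,w')\mid y=c(w,x)=c(w',x)\}\]
is an algebraic set cut out by $2n$ equations in a smooth variety of dimension $(k+2)n$. Here $w$ and $w'$ range over the smooth variety of the curves through the origin, and each of the two incidence conditions comes from the smooth variety of codimension $n$ given by $\fr$.

The set $Z$ contains $H=\{x=y=0\}$. Let $Z'$ be the union of the components of $Z$ which are not contained in $H$. It contains $o$, because $Z$ contains the points $(x,c(w_0,x),w_0,w_0)$. All the components have dimension at least $kn$. By Theorem \ref{conn}, there is a point $(0,0,u)\in H\cap Z'$ with $u\approx(w_0,w_0)$ and $\dim(u/A)\geqslant kn-1$. Each entry of $u$ is generic over $A$.

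For any new $K_0$, there is $(x^*,y^*,u^*)\approx(0,0,u)$ in $Z'\setminus H$ of dimension at least $kn$ over $K_0$. Then $x^*\neq0$. Write $u^*=(w,w')$. If $(x^*,u^*)$ were independent over $A$, we would get
\[y^*\in\acl(Ax^*w)\cap\acl(Ax^*w')=\acl(Ax^*),\]
contradicting Lemma \ref{curves}(2). So Proposition \ref{detect} applies, and $kn-1\leqslant\dim(u/A)\leqslant(k-1)n$.
\end{proof}

The $m+2$ chart coordinates of $z$ satisfy an irreducible polynomial over $\acl_\bK(C)$ which involves all of them. As long as it is a polynomial in the $\ell$-th power of some coordinate, we take this power as the new coordinate. In the end all its partial derivatives are non-zero at $z$. So we may assume that $f,\oplus,\ominus,c$ are \emph{Nash}, that is, given near the origin by regular functions on \'etale neighborhoods. Nash germs have power series expansions. They are closed under composition, and under division by a coordinate which divides the expansion.

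\begin{lemma}\label{tangentp}
Let $g_1,g_2$ be Nash maps, admissible over $A$, of the form
\[g_i(u,x)=a_i(u)x^d+\text{terms of higher order in }x.\]
Suppose that each entry of $u'$ and of $u''$ is generic over $A$, that $a_1(u')=a_2(u'')$, and that $a_1,a_2$ are not constant near $u',u''$ respectively. Then $(u',u'')$ is dependent over $A$.
\end{lemma}
\begin{proof}
Let $k$ be the length of $(u',u'')$. The zero set of $(g_1-g_2)/x^d$ is a hypersurface, and none of its components through $(0,u',u'')$ lies in $\{x=0\}$. So it has a point $(x^*,u'^*,u''^*)\approx(0,u',u'')$ of dimension $k$ over $K_0$ with $x^*\neq0$. If the common value of $g_1$ and $g_2$ there were in $\acl_\bK(K_0x^*)$, then neither $u'^*$ nor $u''^*$ would be generic over $K_0x^*$. The dimension would then be at most $k-1$. We conclude by Proposition \ref{detect} and Remark \ref{rankcond}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{chart} in positive characteristic]
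As in \cite{HS}, we use the first Taylor coefficient which varies. By Lemma \ref{curves}(2), $c(w,x)$ depends on $w$. Let $d\geqslant1$ be least such that the coefficient of $x^d$ in $c(w,x)$ is not constant. Take a generic $w_0$ near $0$ and an entry on which this coefficient depends. Let $w_0[w]$ be the result of replacing that entry of $w_0$ by $w$. Then
\[b(w,x):=c(w_0[w],x)\ominus c(w_0,x)=\theta(w)x^d+\cdots,\]
where, by Lemma \ref{local}, $\theta$ is a homeomorphism from an open subset of $U$ onto a neighborhood of $0$ in $K$. Choose $A$ and $E$ over which these data are defined, and identify $w$ with $\theta(w)$. We have
\[b(\alpha,x)\oplus b(\beta,x)=(\alpha+\beta)x^d+\cdots,\qquad b(\alpha,b(\delta,x))=\alpha\delta^dx^{d^2}+\cdots.\]
The first expansion and Lemma \ref{tangentp} give \eqref{alg} for sums.

Let $\gamma,\alpha,\beta$ be small and jointly generic over $E$, with $\eta=\alpha\beta/\gamma$ small. Take a sufficiently small $\delta$ generic over $E\alpha\beta\gamma$, and $\delta'$ with $\gamma\delta^d=\alpha\delta'^d$. Then also $\beta\delta^d=\eta\delta'^d$. By the second expansion and Lemma \ref{tangentp}, we get $\delta'\in\acl(A\gamma\alpha\delta)$ and $\eta\in\acl(A\beta\delta\delta')$. As $\delta\notin\acl(A\alpha\beta\gamma\eta)$, exchange gives $\eta\in\acl(A\alpha\beta\gamma)$. It remains to add $\gamma$ to $A$ and $E$, and to replace $\theta$ by $\theta/\gamma$.
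\end{proof}

\subsection{Field configuration}\label{secconf}

We finish the proof in case (I), using the following result.

\begin{theorem}[Hrushovski, see {\cite[Theorem 5.4.5]{Pi}} and {\cite[Theorem 3.27]{Po}}]\label{fieldconf}
Let $(g_1,g_2,g_3,x_1,x_2,x_3)$ be a group configuration in a strongly minimal structure, where the $g_i$ have rank two and the $x_i$ have rank one. Suppose that, for each line $(g_i,x_j,x_k)$ of the configuration, the canonical base of the strong type of $x_jx_k$ over $g_i$ has rank two. Then the structure interprets a field of Morley rank one.
\end{theorem}

We read $U$ as a subset of $S$, and give $S$ its induced structure over $A$. A pair $g=(\alpha,\beta)\in F^2$ acts on $F$ by $gt=\alpha t+\beta$. Take small $g,h\in F^2$ and $t\in F$, jointly generic over $E$. By \eqref{alg}, all the entries of
\[(g,\ h,\ hg,\ t,\ gt,\ hgt)\]
are algebraic over $A,g,h,t$. By Lemma \ref{homog} and additivity, the rank of each subtuple is its dimension divided by $n$. So this is a group configuration with the required ranks. If $t'$ is generic and sufficiently close to $t$, then $(t,gt)$ and $(t',gt')$ are independent realizations of one strong type over $Ag$, and together they have rank $4$ over $A$. Hence the canonical base has rank two. The same holds for $h$ and $hg$.

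So $S$ interprets a field of Morley rank one. After naming infinitely many points, $S$ weakly eliminates imaginaries, and finite sets of tuples are coded in $K$. Therefore this field is $\bK$-definably isomorphic to a field definable in $\bK$, of dimension $n$. By Theorem \ref{fields}, it is an extension of $K$ of degree $n$.

\subsection{Interpretability of a field}\label{secint}

We now assume (II). The operations of $F$ are so far only branches of finite-valued definable maps, and we do not know that $\cM$ defines any infinite subset of $U$. We will build a ring from complete types of $\cM$ and then map it to $F$.

Take a sequence in $F$ of infinitely many elements, infinitesimal and jointly generic over a model containing the data of Proposition \ref{chart}. Let $\Lambda$ be the set of non-zero elements of the ring without $1$ which they generate. Every element of $\Lambda$ is generic over $E$. We call a tuple from $\Lambda$ \emph{free} if it is algebraically independent over the prime field. Free tuples are generic over $E$, so they are independent over $A$.

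For a parameter set $B$ and $\lambda\in\Lambda$, let $\nu_\lambda$ be the set of realizations of $\tp(\lambda/B)$. We choose $B\supseteq A$ with $B\ind_A\Lambda$ so that the following hold.
\begin{enumerate}
\item[(a)] For every free tuple $(\lambda_1,\ldots,\lambda_k)$, all the elements of $\nu_{\lambda_1}\times\cdots\times\nu_{\lambda_k}$ have the same type over $B$.
\item[(b)] For every free pair $(\lambda,\kappa)$ and $\circ\in\{+,-,\cdot\}$, the finite number of conjugates of $\lambda\circ\kappa$ over $B\lambda\kappa$ does not drop when $B$ is enlarged to a parameter set independent from $\lambda\kappa$.
\item[(c)] Free tuples are generic over $EB$.
\end{enumerate}
Conditions (a) and (b) are obtained by a chain construction. At each stage we apply Lemma \ref{box} or minimize one of these numbers, and we conjugate the new parameters so that they are independent from $\Lambda$. Then (c) is obtained from Lemma \ref{homog}(2).

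For $a,a'\in\nu_\lambda$, write $a\sim a'$ if $a\equiv_{B'}a'$ for every parameter set $B'\supseteq B$ with $B'\ind_Baa'$. By extension, it is enough to check this for those $B'$ which are independent from any given larger tuple. Lemma \ref{box}, applied to the formula $x\neq y$, shows that $a\sim a'$ implies $a'\in\acl(Ba)$. So $\sim$ is an equivalence relation. Let $I_\lambda=\nu_\lambda/{\sim}$, with the class of $\lambda$ as its base point.

Let $(\lambda,\kappa)$ be free and $(a,b)\in\nu_\lambda\times\nu_\kappa$. We call $e$ a \emph{value} of $a\circ b$ if $(a,b,e)\equiv_B(\lambda,\kappa,\lambda\circ\kappa)$. Values exist by (a).

\begin{lemma}\label{identities}
Taking values gives well-defined maps $\circ:I_\lambda\times I_\kappa\to I_{\lambda\circ\kappa}$. Suppose that two terms agree at a free tuple $(\lambda_1,\ldots,\lambda_k)$, and that in evaluating them the operations are applied only to free pairs. Then they agree on $I_{\lambda_1}\times\cdots\times I_{\lambda_k}$.
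\end{lemma}
\begin{proof}
Let $a\sim a'$ and $b\sim b'$, and let $e,e'$ be values of $a\circ b$ and $a'\circ b'$. Let $B'$ be independent from all these elements over $B$. Since $B'b\ind_Baa'$ and $B'a'\ind_Bbb'$, we have $ab\equiv_{B'}a'b\equiv_{B'}a'b'$. By (b), all the values of $a'\circ b'$ are conjugate over $B'a'b'$. So $e\equiv_{B'}e'$, and $e\sim e'$. For the second assertion, by (a) any tuple of representatives is the image of $(\lambda_1,\ldots,\lambda_k)$ under an automorphism over $B$, and such automorphisms respect the operations.
\end{proof}

Fix $K_0$ and let $\mu=\{\alpha\in F\mid\alpha\approx0\}$. The next lemma is a version of Weil's group chunk argument. Rings are not required to have a unit.

\begin{lemma}\label{ring}
The sets $I_\lambda$ can be identified with one commutative ring $I$, in a way which is invariant under the automorphisms of $\cM$ over $B\Lambda$. The map sending $\alpha$ to the class of $\lambda+\alpha$ is an embedding of rings $\mu\to I$.
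\end{lemma}
\begin{proof}
All the identities below hold by Lemma \ref{identities}. For a free pair $(\lambda,\kappa)$, let $j_{\lambda\kappa}:I_\lambda\to I_\kappa$ be the addition of the base point of $I_{\kappa-\lambda}$. It is a bijection, as it is inverted by a subtraction, and $j_{\kappa\tau}j_{\lambda\kappa}=j_{\lambda\tau}$ for free triples. For arbitrary $\lambda,\kappa$, put $j_{\lambda\kappa}=j_{\tau\kappa}j_{\lambda\tau}$, where $\tau\in\Lambda$ is transcendental over $\lambda,\kappa$. Comparing two choices of $\tau$ with a third one, we see that this is a well-defined transitive system of bijections. It identifies all the $I_\lambda$ with one set $I$, with a base point $0$.

The identity $(x+\tau)+y=(x+y)+\tau$ and commutativity show that the operation on $I$ given by $+:I_\lambda\times I_\kappa\to I_{\lambda+\kappa}$ does not depend on $(\lambda,\kappa)$. It is associative and commutative, $0$ is neutral, and translations are bijective. So $(I,+)$ is an abelian group.

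Let $P_{\lambda,\kappa}:I^2\to I$ be given by the multiplication on $I_\lambda\times I_\kappa$, and put
\[a*b=P_{\lambda,\kappa}(a,b)-P_{\lambda,\kappa}(a,0)-P_{\lambda,\kappa}(0,b).\]
We have $P_{\lambda,\kappa}(0,0)=0$, so $a*0=0*b=0$. For free $(\lambda,\kappa,\tau)$, distributivity reads
\[P_{\lambda,\kappa+\tau}(a,b+e)=P_{\lambda,\kappa}(a,b)+P_{\lambda,\tau}(a,e),\]
and the three corresponding operations $*$ satisfy the same identity. Setting $e=0$, and using the commutativity of multiplication, we see that $*$ does not depend on $(\lambda,\kappa)$. Hence it is bi-additive and commutative. The two sides of the associative law for $P$ are $(a*b)*e$ and $a*(b*e)$, up to summands which each depend on at most two of the variables. Taking the alternating sum over the ways of setting variables to $0$, we find that $*$ is associative.

By (c) and Lemma \ref{local}, for $\alpha,\beta\in\mu$ we have $\lambda+\alpha\in\nu_\lambda$, and the element $(\lambda+\alpha)\circ(\kappa+\beta)$ of $F$ is a value of this operation. So the map $\mu\to I$ does not depend on $\lambda$ and is a homomorphism. If $\alpha$ is in its kernel, then $\lambda+\alpha\in\acl(B\lambda)\subseteq K_0$, so $\alpha=0$.
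\end{proof}

We regard $\mu$ as a subring of $I$. We fix $\lambda$ and write $\nu=\nu_\lambda$, so that $I=\nu/{\sim}$.

\begin{lemma}\label{val}
There is a ring homomorphism $\val:I\to F$ which is the identity on $\mu$. The induced map $\nu\to F$ is the restriction of a $\bK$-definable map. The kernel of $\val$ is invariant under the automorphisms of $\cM$ over $B\Lambda$.
\end{lemma}
\begin{proof}
Let $a\in\nu$ and $\alpha,\beta\in\mu$. A representative $e\in\nu$ of $\alpha*a+\beta$ is obtained by taking values a fixed finite number of times, starting from $a$, from translates of $\alpha,\beta$ by elements of $\Lambda$, and from elements of $\Lambda$. Let $\Psi(a,\alpha,\beta,e)$ say that $\alpha,\beta\in\mu$ and that $e$ can be obtained in this way. This relation is $\bK$-type-definable over $K_0$.

Take $(\alpha,\beta)\in\mu^2$ generic over $K_0a$, and $e$ with $\Psi(a,\alpha,\beta,e)$. Since $\dim(e/K_0a)\leqslant n<2n$, there is a different pair $(\alpha',\beta')$ with $\Psi(a,\alpha',\beta',e)$. Then
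\[(\alpha-\alpha')*a=\beta'-\beta,\]
and $\alpha\neq\alpha'$. Put $\val(a)=(\beta'-\beta)/(\alpha-\alpha')$. As $I$ is a commutative ring and $\mu$ is a domain, this is a well-defined ring homomorphism extending the inclusion of $\mu$ in $F$. Its graph on $\nu$ is $\bK$-type-definable over $K_0$ by means of $\Psi$. By compactness, it is the restriction of a map which is $\bK$-definable over $K_0$.

Let $N$ be the kernel, and suppose that $a\in\nu$ represents an element of $N$. Take $\beta\in\mu$ generic over $K_0a$ and a representative $e$ of $a+\beta$. Then $\beta=\val(e)\in\dcl_\bK(K_0e)$, and $a\in\acl_\bK(K_0e\beta)$. Hence
\[n\geqslant\dim(e/K_0)\geqslant\dim(a/K_0)+n,\]
so $a\in K_0$. Thus $N$ is small. The annihilator of an element outside $N$ is contained in $N$. The annihilator of an element of $N$ contains $\alpha\mu$ for some $\alpha\neq0$, so it is not small. This characterizes $N$ in terms of the ring $I$, and so $N$ is invariant.
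\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $P$ be a polynomial over $\mathbb Z$ without constant term. By Lemma \ref{val}, the relation
\[P(\val(a_1),\ldots,\val(a_k))=0\]
on $\nu^k$ is invariant under the automorphisms of $\cM$ over $B\Lambda$. Both this relation and its complement in $\nu^k$ are $\bK$-type-definable. Their images in the space of $\cM$-types over $B\Lambda$ are therefore closed and disjoint. So the relation is the trace on $\nu^k$ of a set definable in $\cM$.

We apply this to the four equations
\begin{gather*}
y_1=0,\qquad x_1y_2=x_2y_1,\\
(x_1y_2+x_2y_1)y_3=x_3y_1y_2,\qquad x_1x_2y_3=x_3y_1y_2.
\end{gather*}
By compactness, there are a set $X\supseteq\nu$ definable in $\cM$ and a $\bK$-definable extension $\val:X\to F$ such that the pull-backs of these equations to the powers of $X$ are definable in $\cM$. Every element of $F$ is a quotient of two elements of $\mu\subseteq\val(X)$. So the map
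\[\{(a,b)\in X^2\mid\val(b)\neq0\}\longrightarrow F,\qquad(a,b)\mapsto\val(a)/\val(b)\]
is onto. Its domain and the pull-backs of equality, addition and multiplication are definable in $\cM$. Hence $\cM$ interprets $F$.
\end{proof}

\section{Reducts, imaginaries and beyond}\label{secend}

\begin{proof}[Proof of Corollary \ref{corpp}]
Since $\bK$ eliminates $\exists^\infty$, a definable pseudoplane remains a pseudoplane in the monster model, and for some $k$ its incidence relation contains no product of two $k$-element sets. The ranks of Section \ref{secrank}, whose construction does not use non-linearity, are bounded by the dimension. Let $a$ be a point or a line of maximal rank, and let $b\notin\acl(a)$ be incident with $a$. If $a\in\acl(b)$, then $\rk(b)=\rk(ab)>\rk(a)$, which is impossible. So $(a,b)$ is sparse, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corred}]
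By \cite{BV}, a geometric theory which is not weakly one-based has a type-definable \emph{almost quasidesign}. This is a type $r(x,y)$, realized by a pair in which neither entry is algebraic over the other, such that $r(x,b)\cup r(x,b')$ has finitely many realizations whenever neither of $b,b'$ is algebraic over the other. Suppose that every formula of $r$ contains arbitrarily large finite products. By compactness, $r$ then contains the product of an infinite set with a non-constant indiscernible sequence indexed by $\mathbb Z$, which is impossible. So the pair is sparse, and Theorem \ref{main} applies.

In a reduct of $\bK$, single elements have rank at most one, so the reduct is geometric. A tuple of rank one is interalgebraic with one of its coordinates. Hence $n=1$ in Section \ref{secproof}, and the field obtained there is $K$.
\end{proof}

\begin{remark}\label{remend}
\begin{enumerate}
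\item Theorem \ref{main} has a converse: if $\cM$ interprets a $\bK$-definable copy of a finite extension of $K$, then $\cM$ becomes non-linear when this field is added to its universe. Since o-minimal fields eliminate imaginaries, a structure interpretable in such a field interprets an infinite field if and only if it interprets a pseudoplane.
\item Imaginary elements cannot be allowed in the valued case. Let $\bK$ be algebraically closed, and fix an element $\gamma>1$ of the multiplicative value group. Join two closed balls of non-zero radius if one contains the other and the ratio of their radii is $\gamma$. This graph is a forest in which every vertex has infinite degree. Its bipartite double cover is a free pseudoplane, which interprets no infinite group.
\item In characteristic $0$, the proof uses only Theorems \ref{dimension}, \ref{prep} and \ref{calculus}, and Theorem \ref{fields} to identify the field. It applies to the analytic expansions proposed in \cite[Section 4]{KR}. We do not settle the question raised there for arbitrary $C$-minimal fields, nor the case of henselian fields of positive characteristic which are not algebraically closed.
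\end{enumerate}
\end{remark}

\end{document}
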